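\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\qe}{q_{\mathrm{ext}}}
\newcommand{\qi}{q_{\mathrm{int}}}
\newcommand{\qk}{q_{\mathrm{K}}}

\begin{document}
\title[Fourier restriction in large codimension]{The Fourier restriction problem for submanifolds of large codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all $L^p\to L^q$ extension estimates for generic $n$-dimensional submanifolds of $\R^d$, when $d$ is large in terms of $n$ and $d+1$ is not of the form $\binom{n+k}{n}$. For every smooth submanifold of large codimension, we show that bounded densities have the same critical exponent as the constant density, and that Knapp examples predict this exponent up to an error depending only on $n$.
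\end{abstract}

\maketitle

\section{Introduction}

This article proves an analogue of Drury's restriction theorem for submanifolds of arbitrary dimension and large codimension. Let $U:=[0,1]^n$, let $\gamma$ be a smooth map from a neighborhood of $U$ to $\R^d$, and set
$$
\E f(x):=\int_U e^{ix\cdot\gamma(t)}f(t)\,dt .
$$
For a curve with nonvanishing torsion, $\E$ maps $L^p$ to $L^q$ exactly when $q>Q+1$ and $q\ge Qp'$, where $Q=\frac{d(d+1)}2$. The estimates are due to Drury \cite{Drury}. We show that the same statement holds, with the appropriate $Q$, for generic $\gamma$ in every dimension $n$, provided that $d$ is large and avoids a sparse sequence. We also prove the restriction conjecture for bounded densities, up to the endpoint, for \emph{all} smooth $\gamma$ of large codimension.

In their work on extremizers for Drury's inequality, Biswas and Stovall \cite{BS} single out manifolds of intermediate dimension as a direction for further study. For most such manifolds the inequalities themselves have not been known. Optimal ranges are available for certain quadratic and low codimensional examples \cite{Christ,Mock,Ob05} and for complex curves \cite{BH}. Partial results for larger classes are in \cite{BLL,GGO}, and recent necessary conditions are in \cite{BiSun,Deodhar}. The closest predecessor of this paper is that of Basu, Guo, Zhang and Zorin-Kranich \cite{BGZZ}. They bounded oscillatory integrals by measures of sublevel sets, and found the integrability exponent of $\E1$ for the surface parametrized by all monomials of degree at most $k$ in two variables. When that exponent is an even integer, the optimal $L^\infty\to L^q$ range follows.

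Two things are new here. First, we show that for $q>2d$ the sublevel sets control $\E f$ for every bounded $f$, whatever the parity of $q$ and the geometry of $\gamma$. Second, we bound the size of a family of competing Knapp examples. A priori such a family may have about $d$ parameters. We show that only $O_n(1)$ of them matter. Neither step uses any symmetry or curvature.

To state the results, let $\cH_j$ be the space of homogeneous polynomials of degree $j$ on $\R^n$. Define integers $k,r$ and the exponent $Q$ by
$$
d+1=\sum_{j<k}\dim\cH_j+r,\quad 0<r\le\dim\cH_k,\qquad
Q:=\frac1n\Big(\sum_{j<k}j\dim\cH_j+kr\Big).
$$
Thus $nQ$ is the sum of the degrees of the $d+1$ lowest monomials. Their average degree increases with $d$, so
\begin{equation}\label{E:Q large}
Q\ge\tfrac l{n+1}(d+1)\qquad\text{whenever } d+1\ge\tbinom{n+l}n .
\end{equation}
We fix the constants
$$
N_n:=n\tbinom{3n}n,\qquad C_n:=2N_n+2,\qquad b_n:=n(2C_{2n}+2).
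$$

Suppose that at each $t\in U$ the vectors $\partial^\alpha\gamma(t)$, $1\le|\alpha|<k$, are linearly independent, and that together with those of order $k$ they span $\R^d$. Consider the functions $x\cdot(\gamma-\gamma(t))$ that vanish to order $k$ at $t$. Their leading Taylor terms form an $r$-dimensional space $W_t\subseteq\cH_k$. We call $\gamma$ \emph{nondegenerate} if, in addition, there is $c>0$ such that
\begin{equation}\label{E:stable}
w\mapsto w\circ g\ \text{ multiplies $r$-dimensional volume in $W_t$ by at least }c\|g\|^{b_n}
\end{equation}
for all $t\in U$ and all $n\times n$ matrices $g$ with $|\det g|=1$. With $0$ in place of $b_n$, this is the kind of semistability that Gressman \cite{Gressman} used to construct affine measures in arbitrary codimension. Our main result is the following.

\begin{theorem}\label{T:main}
For each $n\ge2$ there is $d_0(n)$ such that the following hold whenever $d\ge d_0(n)$ and $d+1\ne\binom{n+k}n$.
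\begin{enumerate}[\rm(a)]
\item If $\gamma$ is nondegenerate, then $\E$ is bounded from $L^p(U)$ to $L^q(\R^d)$ if and only if
$$
q>Q+1\qquad\text{and}\qquad q\ge Qp'.
$$
These conditions are necessary for every smooth $\gamma$.
\item There is an open dense set of $k$-jets such that $\gamma$ is nondegenerate whenever its $k$-jet lies in this set at each point of $U$. If $n\le r\le\dim\cH_k-n$, the nondegenerate maps contain an open dense subset of $C^\infty(U,\R^d)$.
\end{enumerate}
\end{theorem}

The scale-invariant line $q=Qp'$ is included. In the excluded dimensions $W_t=\cH_k$, so \eqref{E:stable} cannot hold. The range can then be smaller: for the surfaces of \cite{BGZZ}, the integrability exponent of $\E1$ is $Q+2$.

Now let $\gamma$ be arbitrary. Put $\mu(S):=|\{t\in U:\gamma(t)\in S\}|$ and define three exponents in $[0,\infty]$:
\begin{gather*}
\qe:=\inf\{q:\E\text{ maps }L^\infty\text{ to }L^q\},\qquad \qi:=\inf\{q:\E1\in L^q\},\\
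\qk:=\inf\{\kappa:\mu(S)\lesssim|S|^{1/\kappa}\text{ for all convex }S\subseteq\R^d\}.
\end{gather*}
The last condition is Oberlin's formulation of the Knapp examples \cite{Ob03}. The restriction conjecture for bounded densities can be read as the assertion that $\qe=\qi$.

\begin{theorem}\label{T:general}
For all $n\ge1$, $d\ge2$ and every smooth $\gamma$,
$$
\qe\le\max\{\qi,2d\}\qquad\text{and}\qquad \qe\le\max\{\qk,4d\}+C_n .
$$
\end{theorem}

In large codimension the thresholds $2d$ and $4d$ disappear.

\begin{corollary}\label{C:main}
Let $\gamma$ be smooth. If $d+1\ge\binom{3n+2}n$, then $\qe=\qi$. If $d+1\ge\binom{5n+4}n$, then the $L^p\to L^q$ inequality for $\E$ holds when $q>(\qk+C_n)p'$ and fails when $q<\qk\,p'$.
\end{corollary}

\begin{proof}
Pair $\E f$ with a bump function adapted to the dual of a convex set $S$. This shows, as usual, that $\qk\le\qi\le\qe$, and that an $L^p\to L^q$ inequality implies $\mu(S)^{1/p'}\lesssim|S|^{1/q}$. If $t_0,\dots,t_d$ lie in a cube of side $\ell$, Taylor expansion gives
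\begin{equation}\label{E:ball}
\big|\det\big((1,\gamma(t_j))\big)_{j=0}^d\big|\lesssim\ell^{nQ},
\end{equation}
because terms with a repeated multi-index vanish. The image of the cube therefore has convex hull of volume $O(\ell^{nQ})$, and so $\qk\ge Q$. Now apply \eqref{E:Q large} and Theorem~\ref{T:general}, and interpolate with the $L^1\to L^\infty$ bound.
\end{proof}

\section{Outline of proof}

Identify the affine function $P(z)=\beta+x\cdot z$ with the point $(\beta,x)\in\R^{d+1}$, and put
$$
L(P):=\mu(\{|P|\le1\}).
$$
This is essentially the stationary set function of \cite{BGZZ}. In Section~\ref{S:criterion} we show that a bound on the distribution of $L$ gives almost the same bound for $\E f$. The argument is a broad--narrow iteration in the sense of Bourgain and Guth \cite{BG}. It runs over ellipsoids in $\R^d$, and not over cubes in $U$. Sard's theorem controls the narrow case and Plancherel's theorem the broad case.

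In Section~\ref{S:count} we estimate the distribution of $L$ from the Knapp condition. We parametrize the family of sublevel sets that contributes most, and fix their Taylor polynomials of order $2n$ at one point. This uses $N_n$ parameters. Suppose that the sets still move. The convex hull of the region that they sweep out must grow rapidly, since otherwise the swept regions would contribute more. By a duality in linear algebra, the intersection of their convex hulls shrinks equally rapidly. But the sets are tangent to high order, so this intersection has large $\mu$-measure. The Knapp condition then yields a gain that pays for all remaining parameters.

In Section~\ref{S:bilinear} we apply these results to the $2n$-dimensional map $\gamma(t)+\gamma(t')$, with $t$ and $t'$ separated. Nondegeneracy improves its Knapp exponent by more than $C_{2n}$, which gives a bilinear estimate beyond the scaling line. A Whitney decomposition, in the spirit of Tao, Vargas and Vega \cite{TVV}, finishes the proof in Section~\ref{S:final}.

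\subsection*{Future directions}
Our $d_0(n)$ is very large, and the method says nothing new about hypersurfaces. It is natural to ask whether $C_n$ can be replaced by $n$ in Theorem~\ref{T:general}. One may also ask how extremizing sequences behave on the line $q=Qp'$ in Theorem~\ref{T:main}.

\subsection*{Notation}
We write $B^l:=[-1,1]^l$. Implicit constants may depend on $n$, $d$, the exponents, the constants in the hypotheses, and bounds for finitely many derivatives of $\gamma$. They do not depend on $\gamma$ in any other way.

\section{Sublevel sets and polynomial parametrizations}\label{S:prelim}

Let $\Delta(z_0,\dots,z_d):=|\det((1,z_j))_j|$. The convex hull of a bounded set has volume comparable to the supremum of $\Delta$ over tuples from that set. Also, by John's theorem,
\begin{equation}\label{E:polar}
|\{P:|P|\le1\text{ on }S\}|\sim|S|^{-1}
\end{equation}
for bounded convex $S$. Given $q>d+1$, $v\ge0$ and $\mathbf t\in U^{d+1}$, set
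$$
\cM_v(\mathbf t):=\sup_S\frac{\mu(S)^{q-d-1}}{|S|}.
$$
Here $S$ ranges over bounded open convex sets that contain every $\gamma(t_j)$ and satisfy $\mu(S)>v$.

\begin{lemma}\label{L:duality}
If $q>d+1$, then $\int\cM_v\lesssim\int_{\{L>v\}}L^q$ and $\|L\|_q\lesssim\|\E1\|_q$.
\end{lemma}

\begin{proof}
By \eqref{E:polar}, $\cM_v(\mathbf t)$ is bounded by a constant times the integral of $L^{q-d-1}$ over those $P$ with $L(P)>v$ and $|P(\gamma(t_j))|\le1$ for all $j$. Integrating in $\mathbf t$ gives the first inequality.

The second is a classical averaging argument; compare \cite[Section 1.1]{BGZZ}. Take a Schwartz function $\eta\ge\chi_{[-1,1]}$. Then $L(P)\lesssim\int\hat\eta(s)e^{is\beta}\E1(sx)\,ds$. Apply Hausdorff--Young in $\beta$ and then Minkowski's inequality to get
$$
\|L\|_q\lesssim\big\||s|^{-d/q}\hat\eta\big\|_{q'}\|\E1\|_q .
$$
The first factor is finite because $d<q-1$.
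\end{proof}

The next three sections use the following conventions. We choose a large integer $M$, then a small $\delta>0$, then a large degree $D=D(M,\delta)$. Implicit constants may depend on these choices. The parameter $\lambda>0$ is smaller still, and
$$
K:=\lambda^{-\delta}.
$$
We write $X\lessapprox Y$ if $X\lesssim K^CY$ with $C$ independent of $M$ and $\delta$. A quantity is \emph{negligible} if it is $O(\lambda^{M-C})$ for such a $C$. On any cube of side $O(1/K)$, the map $\gamma$ differs negligibly in $C^M$ from its Taylor polynomial $\gamma^*$ of degree $D$.

We use two elementary facts about polynomials of bounded degree, both consequences of the equivalence of norms.
\begin{enumerate}[(P1)]
\item Given $O(1)$ polynomials on a cube, there is a subcube of comparable size on which the modulus of each varies by at most a factor of $2$ and is comparable to its original maximum.
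\item On a cube of side $\sim1$, suppose that a quotient of polynomials has a denominator of essentially constant size. Then its derivatives are bounded by constants times its supremum.
\end{enumerate}

All semialgebraic sets and maps below have complexity bounded independently of $\lambda$. We use quantifier elimination, semialgebraic choice and the B\'ezout bound freely \cite{vdD}. We also need the Yomdin--Gromov lemma, in the following form \cite{BN}.

\begin{lemma}\label{L:YG}
Let $Z\subseteq B^l$ and $F:Z\to B^{l'}$ be semialgebraic. Then $Z$ is the union of the images of $O(1)$ injective semialgebraic maps $\phi:(0,1)^j\to Z$, $0\le j\le l$, such that $\phi$ and $F\circ\phi$ have $C^{D+1}$ norm $O(1)$.
\end{lemma}

One consequence is Yomdin's quantitative Sard theorem. If $h$ is semialgebraic and $C^1$ on $(0,1)^n$, then $h(\{|\nabla h|\le\sigma\})$ is covered by $O(1)$ intervals of length $O(\sigma)$. Another is the following lemma. A similar combination of Lemma~\ref{L:YG} with Taylor approximation was used by Katz and Rogers \cite{KR}.

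\begin{lemma}\label{L:patch}
If $Z,F$ are as in Lemma~\ref{L:YG} and $|Z|\ge\lambda^{M/2}$, then there is an injective $\phi:B^l\to Z$ with $|\det d\phi|\gtrsim K^{-l}|Z|$ everywhere, such that $(\phi,F\circ\phi)$ differs negligibly in $C^1$ from a polynomial map of degree at most $D$.
\end{lemma}

\begin{proof}
Cut the domains of the $l$-dimensional charts into cubes of side $\sim1/K$. One cube has image of measure $\gtrsim K^{-l}|Z|$. On it, Taylor's theorem gives the approximation. Rescale, apply (P1) to the Jacobian of the approximating map, and rescale again.
\end{proof}

\section{A sublevel set criterion}\label{S:criterion}

In this section we reduce extension estimates for bounded densities to a question with no oscillation.

\begin{proposition}\label{P:criterion}
Let $q_1>2d$, and suppose that $|\{L>s\}|\lesssim s^{-q_1}$ for all $s>0$. Then $\|\E f\|_q\lesssim\|f\|_\infty$ for every $q>q_1$.
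\end{proposition}

Let $|f|\le1$. As $\delta$ is arbitrary, it suffices to prove $|\{|\E f|>\lambda\}|\lessapprox\lambda^{-q_1}$. Splitting $f$ into $O(K^n)$ pieces, we may assume that it is supported in a cube $U^*$ of side $\sim1/K$. We must then bound the measure of the set where $|\E f|\gtrsim\lambda_1:=\lambda K^{-n}$. The hypothesis and \eqref{E:polar} give
\begin{equation}\label{E:knapp from L}
|S|\gtrsim\mu(S)^{q_1}\qquad\text{for convex }S.
\end{equation}

Let $\cA$ be a sufficiently fine maximal separated subset of the affine group of $\R^d$, with respect to a left-invariant Riemannian metric. We write $\det A$ for the determinant of the linear part. We consider only those $A\in\cA$ with $\|A\|\lesssim1$ and $|\det A|\gtrsim\lambda_1^{q_1}$.

For each such $A$, apply Lemma~\ref{L:YG} to the set $\{t\in U^*:|A^{-1}\gamma^*(t)|\le3\}$ and the map $\frac13A^{-1}\gamma^*$. Cut the domains of the $n$-dimensional charts into cubes $\theta$ of side $\sim1/K$, and let $\phi_\theta$ be the chart to which $\theta$ belongs. Put
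$$
\Psi_\theta:=A^{-1}\gamma\circ\phi_\theta,\qquad m_\theta:=|\phi_\theta(\theta)|.
$$
The maps $\Psi_\theta$ are bounded in $C^2$. Almost everywhere on $\{|A^{-1}\gamma|\le2\}$ we may write $f=\sum f_\theta$, where $|f_\theta|\le1$ and $f_\theta$ vanishes off $\phi_\theta(\theta)$. Set
$$
F_\theta(x):=\int_{\R^d}\big|\E(f_\theta e^{i\xi\cdot A^{-1}\gamma})(x)\big|\,(1+|\xi|/K)^{-d-1}\,d\xi .
$$
Call $\theta$ \emph{significant at $x$} if $F_\theta(x)\ge\lambda_1/K$. This forces $m_\theta\gtrapprox\lambda$. Call $\theta_1,\dots,\theta_d$, not necessarily distinct, \emph{transversal} if one can choose a first partial derivative of each $\Psi_{\theta_j}$, at the center of $\theta_j$, so that these $d$ vectors have determinant at least $K^{-1/2}$ in modulus.

\begin{lemma}\label{L:stop}
If $|\E f(x)|\gtrsim\lambda_1$, then for some $A$ there is a transversal $d$-tuple of cubes that are significant at $x$.
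\end{lemma}

\begin{proof}
Suppose that we have $A\in\cA$ with $\|A\|\lesssim1$, and a function $\eta$ supported in $\{|z|\le2\}$, such that
\begin{equation}\label{E:stage}
|\partial^\alpha\eta|\lesssim K^{|\alpha|}\quad(|\alpha|\le d+1),\qquad
\big|\E\big(f\,\eta(A^{-1}\gamma)\big)(x)\big|\gtrsim\lambda_1 .
\end{equation}
Initially this holds with $\eta(A^{-1}\gamma)\equiv1$. By \eqref{E:knapp from L}, $|\det A|\gtrsim\lambda_1^{q_1}$, so the cubes for $A$ are defined.

Assume that the conclusion fails for $A$, and put $\sigma:=K^{-1/(2d)}$. A greedy selection shows that the derivatives at the centers of all significant cubes lie within $\sigma$ of one hyperplane $\nu^\perp$, $|\nu|=1$. Hence $|\nabla(\nu\cdot\Psi_\theta)|\lesssim\sigma$ on every significant cube. Apply the quantitative Sard theorem to $\nu\cdot A^{-1}\gamma^*$ in each of the $O(1)$ charts. It follows that the values of $\nu\cdot\Psi_\theta$ on these cubes lie in $O(1)$ intervals of length $O(\sigma)$.

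A partition of unity in $\nu\cdot z$ now splits $\eta$ into a function $\eta_0$ that vanishes on the images of the significant cubes, and $O(1)$ functions supported in slabs of width $O(\sigma)$. All of them obey the derivative bounds in \eqref{E:stage}. In particular $|\hat\eta_0(\xi)|\lesssim(1+|\xi|/K)^{-d-1}$. To estimate the contribution of $\eta_0$, we need the threshold in the definition of significance to be $\lambda_1K^{-n-1}$, and we lower it to this value from now on. None of the preceding statements is affected. By Fourier inversion, $\eta_0$ then contributes at most a constant times the sum of $F_\theta(x)$ over the $O(K^n)$ insignificant cubes, which is $O(\lambda_1/K)$.

One of the slabs therefore contributes $\gtrsim\lambda_1$. Enclosing it in an ellipsoid, we obtain \eqref{E:stage} for some $A'\in\cA$ with $\|A^{-1}A'\|\lesssim1$ and $|\det A'|\lesssim\sigma|\det A|$. By the lower bound on the determinant, this step can occur only $O(1/\delta)$ times. Thus all constants remain bounded, and the process stops.
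\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:criterion}]
Fix $A$ and a transversal tuple with every $m_{\theta_j}\gtrapprox\lambda$. On $\theta_j$, the Jacobian of $\phi_{\theta_j}$ differs negligibly from a polynomial. It is therefore $\lessapprox m_{\theta_j}$ everywhere, and $\gtrsim m_{\theta_j}$ on a subcube of comparable size.

Freeze all variables except the chosen one in each cube. The map $\sum_j\Psi_{\theta_j}(y_j)$ has derivative within $O(1/K)$ of a fixed matrix whose inverse is $O(K^{1/2})$. So it is injective, with Jacobian $\gtrsim K^{-1/2}$. Plancherel's theorem, followed by Minkowski's inequality in the frozen variables and in the $\xi$'s, gives
\begin{equation}\label{E:broad}
\int\prod_{j=1}^dF_{\theta_j}^2\lessapprox|\det A|^{-1}\prod_{j=1}^dm_{\theta_j}^2 .
\end{equation}
For each $A$ there are $\lessapprox1$ tuples. Let $m_A$ be the largest value of $\prod m_{\theta_j}^2$ among those under consideration. By Lemma~\ref{L:stop} and \eqref{E:broad},
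\begin{equation}\label{E:sum A}
|\{|\E f|\gtrsim\lambda_1\}|\lessapprox\lambda^{-2d}\sum_A|\det A|^{-1}m_A .
\end{equation}

For the tuple attaining $m_A$, take pairs $y_j,y_j'$ in the subcubes above such that $|y_j-y_j'|\gtrsim1/K$ and $y_j-y_j'$ makes an angle at most $1/K$ with the chosen coordinate axis. The vectors $\Psi_{\theta_j}(y_j)-\Psi_{\theta_j}(y_j')$ then have determinant $\gtrapprox1$. We obtain a set $\cT_A\subseteq U^{2d}$ with $|\cT_A|\gtrapprox m_A$ and the following property. For $\mathbf t\in\cT_A$, the convex hull of the points $\gamma(t_j)$ lies in the ellipsoid $S_A:=A(\{|z|\le4\})$ and has volume $\gtrapprox|S_A|$.

If $\cT_A$ meets $\cT_{A'}$, then $\|(A^{-1}A')^{\pm1}\|\lessapprox1$. So the sets $\cT_A$ overlap $\lessapprox1$ times. Moreover, if $|P|\le1$ on $S_A$, then $L(P)\gtrapprox\lambda$, and $|P(\gamma(t_j))|\le1$ for all $\mathbf t\in\cT_A$. By \eqref{E:polar} and Fubini's theorem,
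$$
\sum_A|\det A|^{-1}m_A\lessapprox\int_{\{L\gtrapprox\lambda\}}L^{2d}\lessapprox\lambda^{2d-q_1}.
$$
Together with \eqref{E:sum A}, this proves the proposition.
\end{proof}

\section{Counting Knapp examples}\label{S:count}

We now show that a bound for each single convex set controls all of the sublevel sets together.

\begin{proposition}\label{P:count}
Let $\kappa\ge4d$, and suppose that $\mu(S)\lesssim|S|^{1/\kappa}$ for all convex $S$. Then $|\{L>\lambda\}|\lesssim\lambda^{-\kappa-C_n}$ for all $\lambda>0$.
\end{proposition}

We may assume that $\lambda$ is small. The hypothesis, applied to slabs, shows that $L(P)>\lambda$ implies $|P|\lesssim\lambda^{-\kappa}$. Put $q:=\kappa+2N_n$, and choose $v\in\{\lambda,2\lambda,4\lambda,\dots\}$ to maximize
$$
H:=v^q|\{L>v\}|.
$$
It suffices to prove $H\lessapprox\lambda^{-1}$, so we may assume $H\ge1$. Then $v<1$ and $|\{L>v\}|\ge1$. By maximality and Lemma~\ref{L:duality},
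\begin{equation}\label{E:M bound}
\int\cM_v\lesssim H\log(1/\lambda).
\end{equation}

Set $u:=vK^{-2n-1}$, and partition $U$ into cubes of side $\sim1/K$. Given one such cube $U^*$, a \emph{patch for $P$} is a polynomial map $\psi:B^n\to U^*$ of degree at most $D$ such that
$$
u/2\le|\det d\psi|\le4u,\qquad|P\circ\gamma^*\circ\psi|\le4 .
$$
Let $V(\psi)$ be the volume of the convex hull of $\gamma^*(\psi(B^n))$. Patches have bounded coefficients and, by B\'ezout's bound, bounded multiplicity. Replacing $\gamma^*$ by $\gamma$ changes volumes of convex hulls negligibly. Hence
\begin{equation}\label{E:V lower}
V(\psi)\gtrsim u^\kappa .
\end{equation}

\begin{lemma}\label{L:family}
For some $U^*$, there is a family $(P_\omega,\psi_\omega)$, polynomial of degree at most $D$ in $\omega\in B^{d+1}$, in which $\psi_\omega$ is a patch for $P_\omega$ and the following hold.
\begin{enumerate}[\rm(i)]
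\item $|\det\partial_\omega P_\omega|\gtrapprox v^{2N_n}|\{L>v\}|$ everywhere.
\item The coefficients of $\psi_\omega(y)$ of degree at most $2n$ in $y$ vary by $O(u^2)$.
\item For all $\omega$ outside a set of measure $O(1/K)$, every convex $S\supseteq\gamma(\psi_\omega(B^n))$ with $\mu(S)>v$ satisfies
$$
|S|\gtrapprox V(\psi_\omega)\,(\mu(S)/v)^{q-d-1}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega^*$ be the set of $P$, with $|P|\lesssim\lambda^{-\kappa}$, that have a patch with room to spare:
$$
u\le|\det d\psi|\le2u,\qquad|P\circ\gamma^*\circ\psi|\le3,\qquad\operatorname{dist}(\psi(B^n),\partial U^*)\ge\lambda^3 .
$$
This set is semialgebraic. Suppose that $L(P)>v$. Then for some $U^*$, the set of $t\in U^*$ with $|P(\gamma^*(t))|\le2$ and $\operatorname{dist}(t,\partial U^*)\ge\lambda^2$ has measure $\gtrsim vK^{-n}$. Lemma~\ref{L:patch}, (P1) and a contraction of the domain show that $P\in\Omega^*$. We may therefore fix $U^*$ with $|\Omega^*|\gtrsim K^{-n}|\{L>v\}|$.

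Call $P\in\Omega^*$ \emph{bad} if there are a patch $\psi$ for $P$ and a convex $S\supseteq\gamma(\psi(B^n))$ with
$$
\mu(S)>v,\qquad\frac{\mu(S)^{q-d-1}}{|S|}>K^a\,\frac{v^{q-d-1}}{V(\psi)} .
$$
In that case (P1) gives a set of tuples $\mathbf t\in\psi(B^n)^{d+1}$, of measure $\gtrsim u^{d+1}$, on which $\Delta(\gamma(\mathbf t))\gtrsim V(\psi)$. Consequently
$$
\int_{\{\mathbf t:\,|P(\gamma(t_j))|\le5\ \forall j\}}\cM_v(\mathbf t)\,\Delta(\gamma(\mathbf t))\,d\mathbf t\gtrsim K^av^{q-d-1}u^{d+1}.
$$
The integral of the left side over all $P$ is $\lesssim\int\cM_v$. By \eqref{E:M bound}, for $a$ large in terms of $n$ and $d$, the bad $P$ lie in a set of measure at most $K^{-d-2}|\Omega^*|$.

Choose, semialgebraically in $P\in\Omega^*$, a patch $\psi_P$ with room to spare. It has $N_n$ coefficients of degree at most $2n$. Sort the $P$ into $O(u^{-2N_n})$ semialgebraic classes according to the values of these coefficients to precision $u^2$. Some class $\Omega$ has $|\Omega|\gtrsim u^{2N_n}|\Omega^*|$ and a proportion $O(K^{-d-2})$ of bad elements.

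After rescaling, apply Lemma~\ref{L:patch} to $\Omega$ and the map $P\mapsto\psi_P$. The resulting chart $\phi$ is injective, with Jacobian $\gtrsim K^{-d-1}|\Omega|$. Hence $\phi(\omega)$ is bad only for $\omega$ in a set of measure $O(1/K)$. Let $(P_\omega,\psi_\omega)$ be the approximating polynomial family. Then $\psi_\omega$ is a patch for both $P_\omega$ and $\phi(\omega)$, and (i)--(iii) follow.
\end{proof}

The next lemma will convert growth of unions into decay of intersections. Fix an integer $l$ and a real number $h$. For a $(d+1)\times(d+1)$ matrix $X$, let $\rho(X)$ be the largest modulus of a determinant whose $i$th column is a column of $X^{j_i}$, where $0\le j_i\le l$ and $\sum j_i\ge h$.

\begin{lemma}\label{L:transpose}
There is $N=N(d,l,h)$ such that $\rho(X)^N\lesssim\rho(X^{\mathsf T})$ whenever $\|X\|\lesssim1$.
\end{lemma}

\begin{proof}
By multilinearity, $\rho(X)=0$ if and only if $\det(X^{j_0}z_0,\dots,X^{j_d}z_d)=0$ for all vectors $z_i$ and all admissible $(j_i)$. This condition is invariant under similarity, and every complex matrix is similar to its transpose. So the polynomials defining $\rho(X)$ and those defining $\rho(X^{\mathsf T})$ have the same common complex zeros. Now apply Hilbert's Nullstellensatz.
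\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:count}]
Take the family from Lemma~\ref{L:family}, and put $\Gamma(\omega,y):=(1,\gamma^*(\psi_\omega(y)))$. By (P1), after shrinking the cube of parameters $\omega$, there are fixed points $y^0,\dots,y^d$ and a number $V$ such that the matrix $G(\omega)$ with columns $\Gamma(\omega,y^j)$ satisfies $|\det G(\omega)|\sim V(\psi_\omega)\sim V$. By Cramer's rule and (P2),
\begin{equation}\label{E:normalized}
G^{-1}\Gamma\text{ is bounded, together with its derivatives.}
\end{equation}

The velocities of the patches, measured in their own coordinates, are
$$
Y_i:=(d_y\psi_\omega)^{-1}\partial_{\omega_i}\psi_\omega .
$$
Set $T:=1+\max_i\sup|Y_i|$, so that $T\lesssim1/u$, and put $X_i:=G^{-1}\partial_{\omega_i}G$. Since $\partial_{\omega_i}\Gamma=(d_y\Gamma)Y_i$, \eqref{E:normalized} gives $\|X_i\|\lesssim T$. By (P2), the derivatives of $X_i$ and $Y_i$ are also $O(T)$.

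The polynomial $p:=G^{\mathsf T}P_\omega$ is bounded, and $G^{\mathsf T}\partial_{\omega_i}P_\omega=\partial_{\omega_i}p-X_i^{\mathsf T}p$. Hence $|\det\partial_\omega P_\omega|\lesssim V^{-1}T^{d+1}$. By (i),
\begin{equation}\label{E:H}
H\lessapprox v^\kappa V^{-1}T^{d+1}.
\end{equation}
If $T\le\lambda^{-1/(d+1)}$, we are done by \eqref{E:V lower}. Assume the contrary.

By (P1), we may shrink the parameter cube again so that, for some $i$, one component of $Y:=Y_i$ is $\gtrsim T$ in modulus for all $\omega$ and all $y$ in a fixed cube of side $\sim1$. Fix a parameter satisfying (iii) in the middle half of the parameter cube. Move it by $\tau$ in the $i$th direction, where $|\tau|\le c$, and write $\psi_\tau$, $G(\tau)$, $Y(\tau,y)$ for the resulting objects. Put $X:=X_i/T$ at $\tau=0$. Differentiating the identity $G'=GX_i$ repeatedly, we find at $\tau=0$ that
\begin{equation}\label{E:jets}
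G^{-1}G^{(j)}=T^j\big(X^j+O(1/T)\big),\qquad (G^{-1})^{(j)}G=(-T)^j\big(X^j+O(1/T)\big).
\end{equation}
Define $\rho$ using $l:=\lceil2(\kappa+1)(d+1)\rceil$ and $h:=q-d-2$.

\smallskip
\emph{The union of nearby patches.} Let $T_0:=K^a$, with $a$ large and independent of $M$ and $\delta$. For small $\delta$ we have $T_0^l\le T$. Let $S$ be the convex hull of the sets $\gamma(\psi_\tau(B^n))$, $|\tau|\le T_0/T$. Freeze the coordinate of $y$ corresponding to the large component of $Y$. As a function of $\tau$ and the other coordinates, $\psi_\tau(y)$ has Jacobian $\gtrsim uT$ and bounded multiplicity. Therefore $\mu(S)\gtrsim uT_0$, which exceeds $v$.

On the other hand, $\|G^{-1}\|\lesssim\lambda^{-\kappa-1}$ by \eqref{E:V lower}, and $(T_0/T)^l\le\lambda^{\kappa+1}$. Taylor's theorem and \eqref{E:jets} give
$$
G(0)^{-1}G(\tau)=\sum_{j\le l}\frac{(\tau T)^j}{j!}X^j+O(1),\qquad|\tau|\le T_0/T .
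$$
By \eqref{E:normalized}, every point $G(0)^{-1}\Gamma(\tau,y)$ is thus a combination, with bounded coefficients, of the columns of the matrices $T_0^jX^j$, $0\le j\le l$. Hence
$$
|S|\lesssim V\big(T_0^h+T_0^{l(d+1)}\rho(X)\big).
$$
But (iii) gives $|S|\gtrapprox VT_0^{h+1}$, with a loss independent of $a$. Taking $a$ large, we conclude that $\rho(X)\gtrapprox1$. The exponent in Lemma~\ref{L:transpose} does not depend on $\delta$, so
\begin{equation}\label{E:rho}
\rho(X^{\mathsf T})\gtrapprox1 .
\end{equation}

\emph{The intersection of all the patches.} By (ii) and (P2), the coefficients of $\partial_\tau\psi_\tau$ of degree at most $2n$ are $O(u^2)$. The Taylor coefficients of $Y$ at $y=0$ of those degrees are therefore $O(u)$, and
$$
|Y(\tau,y)|\lesssim u+T|y|^{2n+1}.
$$
Put $\varrho:=T^{-1/(2n)}$, so that $\varrho\gtrsim u$. Then $|Y|\lesssim\varrho$ for $|y|\le2\varrho$. After decreasing $c$, a solution of $\dot y=-Y(\tau,y)$ with $|y(0)|\le\varrho$ stays in $\{|y|\le2\varrho\}$ for $|\tau|\le c$. Along it, $\psi_\tau(y(\tau))$ is constant. So the set $Z:=\psi_0(\{|y|\le\varrho\})$ lies in every $\psi_\tau(B^n)$, and $|Z|\gtrsim uT^{-1/2}$.

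Let $z=(1,\gamma^*(t))$ with $t\in Z$. By \eqref{E:normalized}, $G(\tau)^{-1}z$ is bounded for $|\tau|\le c$. By (P2), so are its derivatives in $\tau$. By \eqref{E:jets} and \eqref{E:rho}, we can form a matrix $R$ from rows of the matrices $(G^{-1})^{(j)}G$, $j\le l$, with $|\det R|\gtrapprox T^h$. Then $RG(0)^{-1}z=O(1)$ for all such $z$. Thus the convex hull of $\gamma^*(Z)$ has volume $\lessapprox VT^{-h}$, and the hypothesis of the proposition gives
$$
(uT^{-1/2})^\kappa\lessapprox VT^{-h}.
$$
Since $\kappa\ge4d$ and $N_n\ge3$, we have $h-\kappa/2\ge d+1$. Now \eqref{E:H} yields $H\lessapprox1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:general}]
If $q_1>\max\{\qi,2d\}$, then $L\in L^{q_1}$ by Lemma~\ref{L:duality}, and Proposition~\ref{P:criterion} gives $\qe\le q_1$. If $\kappa>\max\{\qk,4d\}$, then Propositions~\ref{P:count} and~\ref{P:criterion} give $\qe\le\kappa+C_n$.
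\end{proof}

\section{A bilinear extension estimate}\label{S:bilinear}

In this section $\gamma$ is nondegenerate. Write $b:=b_n$ and set
$$
Q_2:=\tfrac12\big(Q-\tfrac bn+1\big),\qquad\text{so that}\qquad2(Q_2+C_{2n})=Q-1 .
$$
By \eqref{E:Q large}, we may take $d$ so large that $k>b$ and $Q_2\ge4d$. For cubes $I,I'\subseteq U$ of the same side $\ell$, write $I\sim I'$ if $\ell\le\operatorname{dist}(I,I')\le6n\ell$. Let $f_I:=f\chi_I$.

\begin{proposition}\label{P:bilinear}
Let $q_0:=Q-\frac12$. If $I\sim I'$ and $\ell$ is sufficiently small, then
$$
\int|\E f_I\,\E f_{I'}|^{q_0/2}\lesssim|I|^{q_0-Q}\|f\|_\infty^{q_0}.
$$
\end{proposition}

We first rescale. Let $t_0\in I$, and let $w_1,\dots,w_r$ be an orthonormal basis of $W_{t_0}$. After a linear change of coordinates, bounded and with bounded inverse, the components of $\gamma(t_0+s)-\gamma(t_0)$ are $s^\alpha+O(|s|^k)$ for $1\le|\alpha|<k$, and $w_j(s)+O(|s|^{k+1})$. Replace $s$ by $\ell s$, and divide these components by $\ell^{|\alpha|}$ and $\ell^k$ respectively. This scaling has determinant $\ell^{-nQ}$, and it gives
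\begin{equation}\label{E:model}
\tilde\gamma(s)=\big((s^\alpha)_{1\le|\alpha|<k},\,(w_j(s))_{j\le r}\big)+O(\ell)
\end{equation}
in every $C^m$ norm, on two separated unit cubes $\tilde I,\tilde I'$. The spaces $W_t$ are unchanged. So $\tilde\gamma$ is nondegenerate, uniformly in $I$ and $I'$. Let $\mu_2$ be the image of Lebesgue measure on $\tilde I\times\tilde I'$ under $\gamma_2(s,s'):=\tilde\gamma(s)+\tilde\gamma(s')$.

\begin{lemma}\label{L:bilinear knapp}
For every $\kappa>Q_2$, we have $\mu_2(S)\lesssim|S|^{1/\kappa}$ for convex $S$, uniformly in $I$ and $I'$.
\end{lemma}

\begin{proof}
It suffices to show that $\mu_2(S)\ge\lambda$ implies $|S|\gtrapprox\lambda^{Q_2}$ for small $\lambda$. We may intersect $S$ with a fixed ball, pass to its $\lambda^Q$-neighborhood, and enlarge the result to an ellipsoid of comparable volume. The set $S^\circ$ of $x\in\R^d$ for which $x\cdot z$ varies by at most $1$ on $S$ then lies in a ball of radius $\lambda^{-Q}$. We must show that $|S^\circ|\lessapprox\lambda^{-Q_2}$.

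Discard a $\lambda^2$-neighborhood of the boundary of $\tilde I\times\tilde I'$, and replace $\gamma_2$ by its Taylor polynomial on a suitable cube of side $\sim1/K$. Lemma~\ref{L:patch} gives a polynomial map $\psi=(\psi_1,\psi_2):B^{2n}\to\tilde I\times\tilde I'$ with $J:=|\det d\psi|\gtrapprox\lambda$, such that $x\cdot\gamma_2\circ\psi$ varies by $O(1)$ for every $x\in S^\circ$. The functions $g_i:=x\cdot\tilde\gamma\circ\psi_i$ are polynomials up to negligible errors in $C^k$. So $|\nabla(g_1+g_2)|\lesssim1$.

Let $J_i:=\det(d\psi_i\,d\psi_i^{\mathsf T})^{1/2}$, and let $\sigma$ be the Hilbert--Schmidt norm of $d\psi_1$. By (P1) and symmetry, we may assume that $J,J_1,J_2,\sigma$ are of essentially constant size and that $J_1\gtrsim J_2$. From now on these symbols denote their values at $0$. Put $\Lambda:=J_1J_2/J\ge1$. The gradients of $g_1$ and $g_2$ lie in the row spaces of $d\psi_1$ and $d\psi_2$. The product of the sines of the principal angles between these spaces is $\sim1/\Lambda$. Hence $|\nabla g_i|\lesssim\Lambda$, and by (P2) the same bound holds for the derivatives of orders up to $k$.

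Let $s:=\psi_1(0)$, $s':=\psi_2(0)$, and define
\begin{align*}
\cJ&:=\{x:|\partial^\alpha(x\cdot\tilde\gamma\circ\psi_1)(0)|\le1\text{ for }1\le|\alpha|\le k\},\\
\cJ'&:=\{x\in\cJ:|\nabla(x\cdot\tilde\gamma)(s')|\le1/J_2\}.
\end{align*}
The least singular value of $d\psi_2$ is $\gtrsim J_2$, so $S^\circ\subseteq C\Lambda\cJ'$.

To estimate $|\cJ|$, filter $\R^d$ by the order of vanishing of $x\cdot(\tilde\gamma-\tilde\gamma(s))$ at $s$. Leading Taylor terms identify the successive quotients, with bounded distortion, with $\cH_1,\dots,\cH_{k-1}$ and $W_s$. Central sections of a symmetric convex body are the largest. So $|\cJ|$ is at most a constant times the product of the volumes of the sets of leading terms of its elements. Let $\Phi$ be the restriction of $d\psi_1(0)$ to its row space, so that $|\det\Phi|=J_1$ and $\|\Phi\|\sim\sigma$. Each leading term $w$ satisfies $\|w\circ\Phi\|\lesssim1$. Composition with $\Phi$ multiplies volume in $\cH_j$ by $J_1^{\,j\dim\cH_j/n}$. Using \eqref{E:stable} for the last factor, we obtain
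\begin{equation}\label{E:J}
|\cJ|\lesssim J_1^{-Q}\big(\sigma J_1^{-1/n}\big)^{-b}.
\end{equation}

This gains nothing if $\Phi$ is nearly isotropic, and in that case we use the second point. By \eqref{E:model}, there is $x_0=O(1)$ such that $x_0\cdot(\tilde\gamma-\tilde\gamma(s))$ vanishes to order $k-1$ at $s$ and is within $O(\ell)$ in $C^1$ of
$$
t\mapsto\big((s'-s)\cdot(t-s)\big)^{k-1}.
$$
Then $c\sigma^{1-k}x_0\in\cJ$, while $|\nabla(x_0\cdot\tilde\gamma)(s')|\gtrsim1$. Hence
$$
|\cJ'|\lesssim|\cJ|\min\{1,\sigma^{k-1}/J_2\}\le|\cJ|\,(\sigma^{k-1}/J_2)^{b/(k-1)}\lesssim|\cJ|\,\sigma^b/J_2 .
$$
With \eqref{E:J} and $J_1\gtrsim J_2$, this gives $|\cJ'|\lesssim J_1^{-Q+b/n}J_2^{-1}\lesssim(J_1J_2)^{-Q_2}$. Therefore
$$
|S^\circ|\lesssim\Lambda^{d-Q_2}J^{-Q_2}\lessapprox\lambda^{-Q_2},
$$
as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:bilinear}]
Apply Propositions~\ref{P:count} and~\ref{P:criterion} to $\gamma_2$, in dimension $2n$. Since $q_0/2>Q_2+C_{2n}$, its extension operator maps $L^\infty$ to $L^{q_0/2}$, uniformly in $I$ and $I'$. Apply this to a tensor product and undo the rescaling.
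\end{proof}

\section{The optimal range}\label{S:final}

We can now complete the proof of Theorem~\ref{T:main}.

\begin{proof}[Proof of sufficiency in (a)]
Let $Q+1<q<\infty$ and $|f|\le\chi_E$. We may assume that $E$ lies in a dyadic cube small enough for Proposition~\ref{P:bilinear} to apply.

Fix $x$, and start with the family consisting of that cube. Given a family of at most $3^n$ dyadic cubes of one size, all touching one of them, choose among their children a cube $I$ that maximizes $|\E f_I(x)|$. Keep $I$ and the children that touch it, and repeat. Each discarded child $I'$ satisfies $I\sim I'$ and $|\E f_{I'}(x)|\le|\E f_I(x)\E f_{I'}(x)|^{1/2}$. The measure of the retained cubes tends to zero. Thus
$$
\|\E f\|_q\lesssim\sum_\ell\Big(\sum_{I\sim I'}\int|\E f_I\,\E f_{I'}|^{q/2}\Big)^{1/q},
$$
where the inner sum runs over dyadic cubes of side $\ell$. We have $|\E f_I|\le|E\cap I|$. By Proposition~\ref{P:bilinear}, the inner sum is at most a constant times
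$$
\ell^{n(q_0-Q)}\sum_I|E\cap I|^{q-q_0}\le\ell^{n(q_0-Q)}\,|E|\,\min\{\ell^n,|E|\}^{q-q_0-1}.
$$
Since $q_0<Q<q-1$, this decays geometrically as $\ell^n$ moves away from $|E|$. Hence $\|\E f\|_q\lesssim|E|^{1-Q/q}$.

This is the restricted type estimate at $q=Qp'$. It holds on an open segment on which $p<q$, so Marcinkiewicz interpolation gives the strong type estimate. H\"older's inequality gives the case $q>Qp'$, and the case $q=\infty$ is trivial.
\end{proof}

\begin{proof}[Proof of necessity in (a)]
The proof of Corollary~\ref{C:main} shows that $q\ge Qp'$ is necessary. Next take $q=Q+1$, which exceeds $d+1$. The tuples $\mathbf t\in U^{d+1}$ of diameter $\sim\ell$ have measure $\sim\ell^{nd}$. By \eqref{E:ball}, they satisfy $\cM_0(\mathbf t)\gtrsim\ell^{n(q-d-1)-nQ}=\ell^{-nd}$. Summing over dyadic $\ell$, we see that $\int\cM_0=\infty$. By Lemma~\ref{L:duality}, $\E1\notin L^{Q+1}$. As $\E1$ is bounded, it lies in no $L^q$ with $q\le Q+1$.
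\end{proof}

\begin{proof}[Proof of (b)]
Put $m:=\dim\cH_k$, so that $0<r<m$, and let $e:=\binom n2+n$. Fix an ordering of the monomials of degree $k$. The Pl\"ucker coordinates $p_I$ of an $r$-plane $W\subseteq\cH_k$ are indexed by sets $I=\{i_1<\dots<i_r\}$. Write $\langle I\rangle:=\sum_j(i_j-j)$. The planes whose echelon form has pivot set $I$ form a cell of codimension $\langle I\rangle$, on which $p_I\ne0$. So the planes with $p_I=0$ for all $\langle I\rangle\le e$ form a set of codimension greater than $e$.

Let $\Sigma$ be the union of these sets over all orderings and all orthogonal changes of variables. It is closed and semialgebraic, and it has codimension greater than $n$ in the Grassmannian. We claim that for large $k$, \eqref{E:stable} holds uniformly on compact sets disjoint from $\Sigma$.

Write $g=O_1\operatorname{diag}(\exp a_1,\dots,\exp a_n)O_2$, with $O_1,O_2$ orthogonal and $\sum a_i=0$. Put $a_*:=\max a_i=\log\|g\|$. Order the monomials by decreasing weight $a\cdot\alpha$. Consecutive weights differ by at most $\max a_i-\min a_i\le na_*$. The sum of the $r$ largest weights is concave in $r$. It equals $ka_*$ at $r=1$, and it equals $-k\min a_i\ge ka_*/n$ at $r=m-1$. So every $I$ with $\langle I\rangle\le e$ has total weight at least $(k/n-ne)a_*$. By compactness, $|p_I(W\circ O_1)|\gtrsim1$ for one such $I$. Volume in $W$ is therefore multiplied by at least $c\|g\|^{k/n-ne}$. This proves the claim once $k/n-ne\ge b_n$.

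The two rank conditions in the definition of nondegeneracy fail on algebraic sets of $k$-jets of codimensions $r+1$ and $m-r+1$. Where both hold, the map that takes a jet to $W$ is a submersion. So the jets that satisfy both rank conditions and have $W\notin\Sigma$ form an open dense set. If the $k$-jet of $\gamma$ lies in this set at each point of $U$, then $\gamma$ is nondegenerate. This condition on $\gamma$ is open.

Finally, if $n\le r\le m-n$, the complementary set of jets has codimension greater than $n$. For any smooth $\gamma$ and almost every polynomial map $\pi$ of degree at most $k$, the $k$-jet of $\gamma+\pi$ therefore avoids it at every point of $U$. This proves density, and completes the proof of Theorem~\ref{T:main}.
\end{proof}

\end{document}
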